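\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\g{\gamma}
\def\e{\varepsilon}
\def\cB{\mathcal{B}}
\def\cQ{\mathcal{Q}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title{Shortcuts through the erased loops of a random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The loop-erasure of a random walk joins the two ends of the walk inside its trace. In dimensions two and three it has supplied the best upper bounds both for the graph distance in the trace and for the least dimension of a curve in a Brownian trace. We show that these bounds are not sharp. If $\beta$ is the growth exponent of loop-erased random walk, then for some $b<\beta$ the trace of an $n$-step walk has expected diameter $O(n^{b/2})$, and any two points of a Brownian trace are joined within it by a curve of dimension at most $b$. In particular, the percolation dimension of planar Brownian motion is strictly less than $5/4$. The proof uses the conditional independence of the erased loops, given the loop-erased path, to find nearly straight shortcuts at many scales.
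\end{abstract}

\section{Introduction}

The {\it trace} of a walk on $\Z^d$ is the graph formed by the vertices it visits and the edges it crosses. Let $(X_n, n=0,1,\ldots)$ be simple random walk from $0$ in dimension $d=2$ or $3$, and let $D_n$ be the diameter of the trace of $X[0,n]$ in its own graph distance. Write $B(z,r)$ for the open Euclidean ball and $\tau_R$ for the exit time of $B(0,R)$.

Erasing the loops of $X[0,\tau_R]$ in the order of their creation leaves a simple path $\g=(\g_0,\ldots,\g_{|\g|})$. Its expected length is $R^{\beta+o(1)}$, where $\beta$ is the {\it growth exponent}. In the plane $\beta=5/4$ \cite{Ken}. In three dimensions $\beta$ exists \cite{Sh1} and lies in $[3/2,5/3]$ \cite{Cai,Law}.

Since $\g$ is a path in the trace, its length bounds the graph distance between the ends of the walk. This comparison goes back at least to Burdzy and Lawler \cite{BL}. Its continuum version concerns Burdzy's {\it percolation dimension} \cite{Bur}, the infimum of the Hausdorff dimensions of the arcs contained in a set. A Brownian trace contains the scaling limit of loop-erased walk \cite{Zhan,SS}, so its percolation dimension is at most $\beta$. For $d=3$, Shiraishi \cite{Sh2} recently proved that the graph distance grows like $n^{\theta+o(1)}$ and identified the least curve dimension with $2\theta$. The bounds recorded there are $1<2\theta\le\beta$.

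To our knowledge, it has remained open in both dimensions whether any path in the trace has a smaller exponent than the loop-erasure. Our main result answers this question.

\begin{Theorem}\label{main}
Let $d=2$ or $3$. There are $b<\beta$ and $C<\infty$ such that for all $n\ge1$,
\begin{equation}\label{diam}
\E D_n\le Cn^{b/2}.
\end{equation}
Moreover, if $W$ is Brownian motion in $\mathbb{R}^d$, then almost surely, for all $0\le s<t$, the set $W[s,t]$ contains a curve from $W_s$ to $W_t$ whose upper box dimension, and hence Hausdorff dimension, is at most $b$.
\end{Theorem}

Thus the percolation dimension of planar Brownian motion is less than $5/4$, and $2\theta<\beta$ in three dimensions. The proof gives no numerical value for $\beta-b$.

Alappattu and Pitman \cite{AP} color a loop-erased walk on the complete graph so as to record where loops were erased. By cutting the walk at last visits, they show that the changes of color are conditionally independent. We use the same decomposition, but mark only those erased loops which provide an unusually direct route past a stretch of $\g$. Given $\g$, the marks at different scales are independent Bernoulli trials, so nearly every part of $\g$ is eventually bypassed. The general plan of improving a canonical path by shortcuts at many scales is that of Damron, Hanson and Sosoe \cite{DHS} for critical percolation.

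Section \ref{prf} derives (\ref{diam}) from a contraction estimate, which is proved in Section \ref{loops}. The Brownian statement is deduced in Section \ref{scal}, and Section \ref{open} lists some remaining problems.

\section{Proof of Theorem \ref{main}}\label{prf}

To obtain both parts of the theorem, we allow several ways of measuring a path. A {\it gauge} is a positive function $\ell$ on nonempty finite sequences in $\Z^d$ which is invariant under translation and reversal, and subadditive under concatenation. The number of terms is an example. Paths in a graph may pause at a vertex.

For a walk $\omega$, let $L(\omega)$ be the infimum of $\ell$ over paths in the trace of $\omega$ joining its two ends. Let $\Delta(\omega)$ be the maximum of $L$ over all segments of $\omega$. Both are subadditive when $\omega$ is cut into segments, and $\Delta$ does not increase on passing to a segment. For $R\ge1$ put
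$$f(R):=\E L(X[0,\tau_R]),\qquad F(R):=\E\Delta(X[0,\tau_R]).$$
Constants $c,C$ depend only on $d$, and $C_s$ may also depend on a parameter $s$. No constant, and no threshold implied by ``large $R$'', depends on the gauge.

The central estimate is the following.

\begin{Proposition}\label{contract}
For every $\eta>0$ there is $\rho\in(0,1)$ such that, for all large $R$ and every gauge,
$$f(R)\le\eta HR^\beta,\qquad\text{where } H:=\sup_{\rho R\le r\le R}F(r)/r^\beta .$$
\end{Proposition}

To pass from $f$ back to $F$, we cut the walk into blocks. For $r\ge1$, let $t_0=0$ and let $t_{i+1}$ be the first exit time from $B(X_{t_i},r)$ after $t_i$. The segments $X[t_i,t_{i+1}]$ are the {\it $r$-blocks}. Up to translation they are independent copies of $X[0,\tau_r]$. Since $\E\tau_r\ge r^2$, every set $A$ satisfies
\begin{equation}\label{count}
\E\,\#\{i:t_i<\tau_R,\ X_{t_i}\in A\}\le r^{-2}\,\E\,\#\{t<\tau_{R+r}:\dist(X_t,A)<r\}.
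\end{equation}
In particular, for $r\le R$, the expected number of $r$-blocks starting before $\tau_R$ is at most $C(R/r)^2$.

\begin{Lemma}\label{tail}
For every gauge, all $R\ge K\ge1$ and all $\lambda>0$,
\begin{eqnarray}
\P\big(\Delta(X[0,\tau_R])>\lambda F(R)\big)&\le&Ce^{-c\lambda},\label{exp}\\
F(R)&\le&CK^2f(R/K)+CK^{1/2}F(R/K).\label{chain}
\end{eqnarray}
\end{Lemma}

\begin{proof}
Normalize $\ell$ to equal $1$ on single points. Then adding a step increases $\Delta$ by at most $1$, and $F\ge1$. Cutting into $R$-blocks and using Wald's identity gives $F(2R)\le CF(R)$.

Let $T_0=0$, and let $T_{k+1}$ be the first $t$ for which $\Delta(X[T_k,t])>2F(2R)$. If $T_k<\tau_R$, then $X[T_k,\tau_R]$ is an initial segment of a walk run to distance $2R$. So the strong Markov property and Markov's inequality give $\P(T_k\le\tau_R)\le2^{-k}$. If $T_k>\tau_R$, then $\Delta(X[0,\tau_R])\le k(2F(2R)+1)$. This proves (\ref{exp}).

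Now let $L_i,\Delta_i$ be the values of $L,\Delta$ on the $(R/K)$-blocks starting before $\tau_R$. Any segment of the walk consists of complete blocks and at most two partial ones. Hence
$$\Delta(X[0,\tau_R])\le\sum_iL_i+2\Big(\sum_i\Delta_i^4\Big)^{1/4}.$$
Taking expectations, with Wald's identity, Jensen's inequality and (\ref{exp}), gives (\ref{chain}).
\end{proof}

\begin{proof}[Proof of formula (\ref{diam})]
In (\ref{chain}) choose $K\ge2$ with $CK^{1/2-\beta}\le1/4$. Then apply Proposition \ref{contract} at radius $R/K$, with $\eta$ so small that $CK^{2-\beta}\eta\le1/4$. We obtain $a\in(0,1/2)$ and $R_0\ge1/a$ such that, for every gauge and $R\ge R_0$,
\begin{equation}\label{half}
\frac{F(R)}{R^\beta}\le\frac12\sup_{aR\le r\le R/2}\frac{F(r)}{r^\beta}.
\end{equation}
Fix $b\in(1,\beta)$ with $a^{b-\beta}\le3/2$.

Let $N(\omega,u)$ be the least number of consecutive pieces, each of Euclidean diameter less than $u$, into which the sequence $\omega$ can be partitioned. Define the gauge
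\begin{equation}\label{gauge}
\ell_R(\omega):=\sum_{k\ge0,\ 2^k\le8R}2^{kb}N(\omega,2^k),
\end{equation}
and let $\Psi(R)$ be the value of $F(R)$ for this gauge.

Suppose $1\le r\le R$. A path in the trace of $X[0,\tau_r]$ has $N(\omega,2^k)=1$ whenever $2^k>8r$, so it satisfies $\ell_R(\omega)\le\ell_r(\omega)+CR^b$. Applying (\ref{half}) to $\ell_R$ therefore gives
$$\frac{\Psi(R)}{R^b}\le\frac34\sup_{aR\le r\le R/2}\frac{\Psi(r)}{r^b}+C\qquad(R\ge R_0).$$
Since $\Psi$ is bounded on $[1,R_0]$, induction yields $\Psi(R)\le CR^b$.

The expected number of $\sqrt n$-blocks starting before time $n$ is bounded. Consequently
\begin{equation}\label{fixed}
\E\Delta(X[0,n])\le Cn^{b/2}\qquad\text{for the gauge }\ell_{\sqrt n}.
\end{equation}
The term $k=0$ of (\ref{gauge}) exceeds the number of edges crossed by a path, so (\ref{diam}) follows.
\end{proof}

\section{The erased loops}\label{loops}

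\subsection{Relation to the loop soup}

Let $\sigma_i$ be the time of the last visit of $X[0,\tau_R]$ to $\g_i$. The loop-erasure of $X[0,\sigma_i]$ is $(\g_0,\ldots,\g_i)$, and the rest of the stopped walk avoids these points. Cutting at the times $\sigma_i$ factors the probability of a trajectory. Given $\g$, the loops erased at the different vertices are therefore independent, and the one at $\g_i$ is chosen with its random walk weight among loops in $B(0,R)\setminus\{\g_0,\ldots,\g_{i-1}\}$. On the complete graph this is the independence found in \cite{AP}.

We use its standard Poisson form \cite[Chapter 9]{LL}. The {\it loop soup} is the Poisson process of rooted nearest-neighbor loops in $B(0,R)$ in which each loop of length $t\ge2$ has intensity $(2d)^{-t}/t$. It can be coupled with the walk so that
\begin{quote}
the soup is independent of $\g$, and the trace of $X[0,\tau_R]$ is the union of $\g$ and the loops of the soup which meet $\g$.
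\end{quote}
We work with this coupling from now on.

A nearly straight segment of size $r$ consists of only about $1/\e$ pieces of size $\e r$, whereas a stretch of $\g$ of that size has about $\e^{-\beta}$. The next lemma finds such segments in the soup. Here $\capa$ denotes random walk capacity in $\Z^3$.

\begin{Lemma}\label{bridge}
There is $C_1$ with the following property. For every $\kappa\in(0,1)$ and every $\e>0$ small enough in terms of $\kappa$, there is $p>0$ such that the following holds for all large $r$, every gauge, and every $z$ with $B(z,50r)\subset B(0,R)$. With probability at least $p$, the soup contains a loop of diameter in $[r,100r]$ having a segment $\omega$ such that
\begin{equation}\label{cheap}
\Delta(\omega)\le C_1\e^{-1}F(\e r)
\end{equation}
and
\begin{itemize}
\item if $d=2$, the trace of $\omega$ contains a circuit in $B(z,5r)$ surrounding $B(z,r)$;
\item if $d=3$, $\omega$ meets each of two prescribed sets $A_1,A_2\subset B(z,r)$ of capacity at least $\kappa r$.
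\end{itemize}
\end{Lemma}

\begin{proof}
We first choose a polygonal line. For $d=2$, let its successive vertices be $z+rv$ for
$$v=(-2,-3),\ (-2,2),\ (2,2),\ (2,-2),\ (-3,-2).$$
This line crosses itself and surrounds $B(z,2r)$. For $d=3$, subadditivity of capacity gives $z_i\in A_i$ with
$$\capa\big(A_i\cap B(z_i,\e r/10)\big)\ge c\e^3\kappa r.$$
Take the line from $z+(3r,0,0)$ to $z_1$ and then to $z_2$. In either case, place points $y_0,\ldots,y_n$ along the line, including its vertices, at spacing at most $\e r/10$ and with $n\le C/\e$.

Start a walk at $x\in B(y_0,\e r/10)$ and run it in stages. Stage $k$ succeeds if the walk reaches $B(y_k,\e r/10)$ before moving distance $\e r$ from where the stage began. This has conditional probability at least $c$. For $d=3$, after the stage aimed at $z_i$ insert one more, whose target is $A_i$. The Green function of a ball of radius $\e r$, from its center, is at least $c/(\e r)$ within half that radius. So by last-exit decomposition the extra stage succeeds with probability at least $c\e^2\kappa$. We stop at the first failure.

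For small $\e$, all stages succeed with probability at least $e^{-C_2/\e}$, where $C_2$ depends only on $d$. The resulting walk $\omega$ lies in $B(z,5r)$, has diameter at least $r$, and has the required geometric property.

Each stage is an initial segment of a walk run to distance $\e r$. By (\ref{exp}), its value of $\Delta/F(\e r)$ has a uniformly bounded conditional exponential moment. So does its duration divided by $(\e r)^2$. If $C_1$ is large, Chernoff's bound shows that, outside an event of probability $\frac12e^{-C_2/\e}$, (\ref{cheap}) holds and the total duration is at most $C_1\e r^2\le r^2$.

Given all this, fix an even $t\in[2r^2,3r^2]$. The walk is back at $x$ at time $t$, without having left $B(z,50r)$, with probability at least $cr^{-d}$. Sum over $t$ with weight $1/t$, and over $x$. The loops in question have total intensity at least $c\e^de^{-C_2/\e}$, which proves the lemma.
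\end{proof}

\subsection{Known estimates for the loop-erased walk}

For $0<s<1/10$ let
$$U_s:=\{x:sR\le|x|\le(1-s)R\}.$$
An {\it $r$-cube} is a set $Q=r(k+[0,1)^d)$ with $k\in\Z^d$. We write $z_Q$ for its center and put $B_Q:=B(z_Q,10r)$. Three facts about $\g$ will be used.

First, $R^{-1}\g$ converges in law, in the Hausdorff metric, to a random compact set $\mathcal K$ \cite{LSW,Koz,LS2}. For $s\le|x|\le1-s$ it satisfies
$$\P(\dist(x,\mathcal K)\le\rho)\le C_s\rho^{d-\beta}.$$
In the plane this is the one-point estimate for radial SLE$_2$ \cite{Bef,AKL}, and in three dimensions it is contained in \cite[Theorem 1.4]{HLS}. Hence, for each fixed $\rho\le s/100$ and all large $R$,
\begin{equation}\label{one}
\sum_Q\P(\g\cap B_Q\ne\emptyset)\le C_s\rho^{-\beta},
\end{equation}
where the sum is over the $\rho R$-cubes meeting $U_s$.

The other two facts are needed only for $d=3$. The second is the two-point bound
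\begin{equation}\label{two}
\P(x,y\in\g)\le C_sR^{\beta-3}(1+|x-y|)^{\beta-3}\qquad(x,y\in U_s);
\end{equation}
see \cite{LS2}, which builds on \cite{Sh1,LS1}.

Third, the curves $t\mapsto R^{-1}\g_{tR^\beta}$ converge in law, uniformly and together with their finite durations. The limit is parametrized by a measure $\mu$ on $\mathcal K$. For every dyadic box $V$ away from the origin and the unit sphere, the $\beta$-dimensional Minkowski content of $\mathcal K\cap V$ is almost surely a fixed constant times $\mu(V)$ \cite{LS2,HLS}.

Consider the part of the limit curve traversed in a time interval $[u,v]$ and lying in $\{s/2\le|x|\le1-s/2\}$. By outer regularity it is covered by finitely many such boxes of total $\mu$-measure at most $2(v-u)$. This bounds its upper Minkowski content. Hence there is $C_0$ such that for all $s$ and $0\le u<v$,
\begin{equation}\label{mink}
\lim_{\rho\to0}\limsup_{R\to\infty}\P\Big(\g[uR^\beta,vR^\beta]\cap U_s\text{ meets more than }C_0(v-u)\rho^{-\beta}\text{ of the $\rho R$-cubes}\Big)=0.
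\end{equation}
Indices greater than $|\g|$ are ignored here and below.

\subsection{The parts without shortcuts}

Where no shortcut is found, we travel inside the blocks of the original walk. Blocks which contribute to $\g$ are not typical, so their cost needs an estimate. For an $r$-cube $Q$, consider the $r$-blocks for which $[t_i,t_{i+1})$ contains some $\sigma_j$ with $\g_j\in Q$. They cover $\g\cap Q$. Let $N_Q$ be their number, and $Y_Q$ the sum of their values of $\Delta$.

\begin{Lemma}\label{blocks}
If $r$ is large, $r\le sR/100$, and the $r$-cube $Q$ meets $U_s$, then
$$\E N_Q\le C\,\P(\g\cap B_Q\ne\emptyset),\qquad \E Y_Q^2\le CF(r)^2\,\P(\g\cap B_Q\ne\emptyset).$$
\end{Lemma}

\begin{proof}
Put $z=z_Q$. Number the blocks which start in $B(z,3r)$ before $\tau_R$ by $k=1,\ldots,n$. They include all blocks counted by $N_Q$, and they stay in $B(z,5r)$. Let $S_k$ be the starting time of block $k$, and $\Delta_k$ its value of $\Delta$. Let $\alpha_k$ be the part of the loop-erasure of $X[0,S_k]$ strictly before its first vertex in $B_Q$. Define
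$$E_k:=\{k\le n,\ X[S_k,\tau_R]\cap\alpha_k=\emptyset\}.$$

On $E_k$, the path $\g$ begins with $\alpha_k$ followed by a vertex of $B_Q$. Also, if block $k$ is counted by $N_Q$, then $E_k$ occurs. Indeed, the block itself avoids $\alpha_k$, so $\alpha_k$ is still part of the loop-erasure at the relevant time $\sigma_j$, and is avoided afterwards.

Condition on the walk up to $S_k$ and on $E_k$. The remaining walk is the Doob transform of simple random walk by
$$h(y):=\P_y(\text{the walk leaves $B(0,R)$ before hitting }\alpha_k).$$
This function is harmonic in $B_Q$, so by Harnack's inequality its values on $B(z,5r)$ are comparable. In particular, the law of a conditioned block starting in $B(z,3r)$ is at most $C$ times the law of an unconditioned one.

Simple random walk killed on $\alpha_k$ spends expected time at most $Cr^2$ in $B(z,4r)$. For $d=3$ this holds without killing. For $d=2$ it holds because $\alpha_k$ crosses the annulus between radii $11r$ and $20r$ about $z$, so that with probability at least $c$ the walk is killed within $r^2$ steps of any visit to $B(z,4r)$. Argue as in (\ref{count}), and use Harnack's inequality again. From any point of $B(z,5r)$, the conditioned walk starts a bounded expected number of blocks in $B(z,3r)$. Together with (\ref{exp}), this gives
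\begin{equation}\label{cond}
\E(n-k+1\mid E_k)\le C_3,\qquad \E\Big(\Delta_k\sum_{l=k}^n\Delta_l\ \Big|\ E_k\Big)\le CF(r)^2.
\end{equation}

At most $2C_3$ indices $k\le n$ satisfy $n-k+1\le2C_3$. By Markov's inequality, therefore,
$$\sum_k\P(E_k)\le2\sum_k\P(E_k,\ n-k+1\le2C_3)\le4C_3\,\P(\g\cap B_Q\ne\emptyset).$$
The lemma now follows from (\ref{cond}), since
$$N_Q\le\sum_k1_{E_k}\qquad\text{and}\qquad Y_Q^2\le2\sum_k1_{E_k}\Delta_k\sum_{l=k}^n\Delta_l. \qedhere$$
\end{proof}

It remains to bypass most of $\g$ at small cost.

\begin{Proposition}\label{cover}
For every $s\in(0,1/10)$ and $\xi\in(0,1)$ there is $\rho\in(0,s/100)$ such that the following holds for all large $R$ and every gauge, with $H$ as in Proposition \ref{contract}. With probability at least $1-\xi$, there are a family $\cB$ of walks in the trace of $X[0,\tau_R]$ and a family $\cQ$ of $\rho R$-cubes meeting $U_s$, such that
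\begin{itemize}
\item[(i)] some path in that trace from $0$ to $X_{\tau_R}$ uses only vertices of members of $\cB$, vertices of $\g$ in members of $\cQ$, and vertices of $\g\setminus U_s$;
\item[(ii)] $\sum_{\omega\in\cB}\Delta(\omega)\le\xi HR^\beta$;
\item[(iii)] $|\cQ|\le\xi\rho^{-\beta}$.
\end{itemize}
\end{Proposition}

\begin{proof}[Proof of Proposition \ref{contract}]
Suppose that the vertices of a path in the trace from $0$ to $X_{\tau_R}$ are covered by walks $\omega_1,\ldots,\omega_m$ in the trace. Then
\begin{equation}\label{glue}
L(X[0,\tau_R])\le\sum_i\Delta(\omega_i).
\end{equation}
To see this, choose an $\omega_i$ containing the current vertex, and move within its trace to the last vertex of the path that it contains. Take one more step along the path, and repeat. No $\omega_i$ is used twice.

Cover $\g\setminus U_s$ by the $sR$-blocks which start before $\tau_R$ and meet the complement of $U_s$, truncated at $\tau_R$. The walk spends expected time at most $C(sR)^2\log(1/s)$ within distance $4sR$ of the origin or of the sphere of radius $R$ before $\tau_{(1+s)R}$. By (\ref{count}) and Wald's identity, these blocks contribute at most
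$$C\log(1/s)F(sR)\le Cs^\beta\log(1/s)HR^\beta$$
to the expectation of the sum in (\ref{glue}).

On the event of Proposition \ref{cover}, the Cauchy--Schwarz inequality gives
$$\sum_{Q\in\cQ}Y_Q\le\Big(\xi\rho^{-\beta}\sum_QY_Q^2\Big)^{1/2},$$
where the last sum is over all $\rho R$-cubes meeting $U_s$. By Lemma \ref{blocks} and (\ref{one}), the right side has expectation at most
$$C_s\sqrt\xi\,\rho^{-\beta}F(\rho R)\le C_s\sqrt\xi\,HR^\beta.$$
The complementary event contributes at most $C\sqrt\xi F(R)$ to $f(R)$, by (\ref{exp}). Altogether,
$$f(R)\le\big(Cs^\beta\log(1/s)+\xi+C_s\sqrt\xi\,\big)HR^\beta.$$
Choose first $s$ and then $\xi$ small.
\end{proof}

\subsection{Shortcuts in the plane}

\begin{proof}[Proof of Proposition \ref{cover} for $d=2$]
Put $r_j=128^{-j}sR$ for $j\ge1$, so that the grids of $r_j$-squares are nested. We choose $\e$, then $J$, and then $\rho$ so that $\rho R$ is one of the $r_j$ and $\rho R\le\e r_J$. Let $p$ be given by Lemma \ref{bridge}.

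For $1\le j\le J$ and each $r_j$-square $Q$ meeting $U_s$, consider the event of that lemma with $z=z_Q$ and $r=r_j$. Using an independent coin, choose a subevent of probability exactly $p$, and {\it mark} $Q$ when it occurs. The ranges $[r_j,100r_j]$ are disjoint. So marks at different levels are independent, and all marks are independent of $\g$.

Call a square {\it selected} if it meets $\g\cap U_s$, is marked, and lies in no larger marked square. Let $\cB$ contain one segment from Lemma \ref{bridge} for each selected square. The circuit in this segment separates the square from both ends of $\g$. It therefore meets $\g$, and the whole loop lies in the trace. Let $\cQ$ consist of the $\rho R$-squares which meet $\g\cap U_s$ and lie in no marked square.

To check (i), start with the path $\g$ and treat the circuits one at a time. If the current path meets a circuit, replace the part between its first and last visits by an arc of the circuit. At the end, any vertex of the path which is not on a circuit belongs to $\g$ and lies in no selected square.

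By (\ref{one}), (\ref{cheap}) and independence,
$$\E\sum_{\omega\in\cB}\Delta(\omega)\le\sum_{j=1}^JC_s(R/r_j)^\beta\,p(1-p)^{j-1}\,C_1\e^{-1}H(\e r_j)^\beta\le C_sC_1\e^{\beta-1}HR^\beta$$
and
$$\E|\cQ|\le C_s(1-p)^J\rho^{-\beta}.$$
Since $\beta>1$, taking $\e$ small and then $J$ large gives (ii) and (iii) by Markov's inequality.
\end{proof}

\subsection{Shortcuts in three dimensions}

A loop no longer separates space, so we mark intervals of $\g$ instead of cubes.

\begin{proof}[Proof of Proposition \ref{cover} for $d=3$]
Parameters are chosen in the order $T,K,M,\e,J,\rho$, and $R$ is then taken large. Here $T,M,J$ are integers, $K\ge1$, and $M$ is a multiple of $3$ with $KM^{-1/\beta}\le s/200$. For $0\le j\le J$ put
$$m_j:=M^{J-j}\lfloor M^{-J}R^\beta\rfloor,\qquad r_j:=Km_j^{1/\beta}.$$
The {\it intervals of level $j$} are the sets of indices $[km_j,(k+1)m_j)$ which meet $[0,|\g|]$. Those of level $J$ are called {\it cells}. As $R^{-\beta}|\g|$ is tight, we can fix $T$ so that the event
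$$G:=\{|\g|<Tm_0\}$$
has probability at least $1-\xi/4$ for large $R$.

\smallskip\noindent{\it Good intervals.}
An interval $I$ is {\it relevant} if $\g(I)$ meets $U_s$. A relevant interval of level $j$, where $1\le j<J$, is {\it good} if
\begin{equation}\label{good}
\diam\g(I)<r_j\qquad\text{and}\qquad\sum_{x,y\in\g(I)}\frac1{1+|x-y|}\le\frac{K^3m_j^2}{r_j},
\end{equation}
and {\it bad} otherwise.

The indices $i$ for which $\sigma_i$ falls in a given $(r_j/10)$-block are consecutive, and their image under $\g$ has diameter less than $r_j$. They can therefore meet at most two level-$j$ intervals violating the first condition in (\ref{good}). By Lemma \ref{blocks} and (\ref{one}), the expected number of relevant intervals violating it is at most
$$C_s(R/r_j)^\beta=C_sK^{-\beta}R^\beta/m_j.$$
Relevant intervals satisfying the first condition have image in $U_{s/2}$. By (\ref{two}), the sums in (\ref{good}) for these intervals have expected total at most
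$$C_sR^\beta r_j^{\beta-1}=C_sK^\beta R^\beta m_j/r_j.$$
So the expected number violating only the second condition is at most $C_sK^{\beta-3}R^\beta/m_j$. Since $1<\beta<2$, at each level
\begin{equation}\label{bad}
\E\,\#\{\text{cells contained in bad intervals of that level}\}\le C_sK^{-1}M^J.
\end{equation}

A good interval cannot contain the last index of $\g$, so it has its full length $m_j$. Recall the variational bound
$$\capa A\ge c|A|^2\Big/\sum_{x,y\in A}(1+|x-y|)^{-1}.$$
It shows that the images of the first and last thirds of a good interval have capacity at least $\kappa r_j$, with $\kappa=cK^{-3}$. {\it Mark} the interval if the event of Lemma \ref{bridge} occurs for these two sets, with $r=r_j$ and $z$ the first point of $\g(I)$. Given $\g$, each good interval is marked with probability at least $p=p(K,\e)$. Marks at different levels are conditionally independent, since $r_j>100r_{j+1}$.

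\smallskip\noindent{\it Choosing the shortcuts.}
Go through the levels $1,\ldots,J-1$ in order, and {\it select} every marked interval $I$ which has not been discarded. Put its segment $\omega$ into $\cB$. This segment meets $\g$, and so lies in the trace. Choose $u$ in the first third of $I$ and $v$ in the last third with $\g_u,\g_v\in\omega$. Discard the children of $I$ which meet $[u,v]$, together with all their descendants.

The intervals $[u,v]$ so obtained are disjoint. We can thus replace each $\g[u,v]$ by a path in the corresponding $\omega$. Each $[u,v]$ contains the middle third of its interval $I$, so the selected intervals have total length at most $3|\g|$. On $G$, (\ref{cheap}) gives
$$\sum_{\omega\in\cB}\Delta(\omega)\le C_1\e^{\beta-1}HK^\beta\sum_{I\text{ selected}}|I|\le3C_1TK^\beta\e^{\beta-1}HR^\beta.$$
Choose $\e$ small enough that this implies (ii).

\smallskip\noindent{\it Counting what is left.}
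Call a relevant cell {\it left over} if it was never discarded, or if it lies in one of the two children of a selected interval which contain $u$ and $v$. Every vertex of $\g\cap U_s$ which was not bypassed has its index in such a cell. On $G$, at most $6TM^{J-1}$ cells are of the second kind.

A cell which was never discarded lies in the middle third of no marked ancestor. There are three possibilities for it.
\begin{itemize}
\item It lies in the middle third of fewer than $J/4$ of its ancestors of levels $1,\ldots,J-1$. This is a condition on the base-$M$ digits of its position. By Chebyshev's inequality, at most $CTM^J/J$ cells in $[0,Tm_0)$ satisfy it.
\item It has more than $J/8$ bad ancestors. By (\ref{bad}), the expected number of such cells is at most $8C_sK^{-1}M^J$.
\item It lies in the middle third of at least $J/8$ good ancestors. Given $\g$, these are all unmarked with probability at most $(1-p)^{J/8}$.
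\end{itemize}
Hence
$$\E\big(1_G\,\#\{\text{cells left over}\}\big)\le M^J\Big(\frac{6T}M+\frac{CT}J+\frac{C_s}K+T(1-p)^{J/8}\Big).$$
Since $p$ does not depend on $J$, the stated order of choices allows us to make the bracket at most $\xi^2/(8C_0)$. Then, with probability at least $1-\xi/2$, the event $G$ occurs and at most $\xi M^J/(2C_0)$ cells are left over.

For large $R$, each of the $TM^J$ possible cells in $[0,Tm_0)$ lies in $R^\beta$ times a fixed interval of length $2M^{-J}$. By (\ref{mink}), we can choose $\rho$ so small that $\rho R\le\e r_J$ and the following has probability at least $1-\xi/4$: for each of these cells $I$, the set $\g(I)\cap U_s$ meets at most $2C_0M^{-J}\rho^{-\beta}$ of the $\rho R$-cubes. Let $\cQ$ consist of the cubes met in this way by the cells left over. Then (i) and (iii) hold.
\end{proof}

\section{The scaling limit}\label{scal}

The gauge (\ref{gauge}) controls a single path at all scales at once, which allows us to pass to the continuum.

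\begin{proof}[Proof of the second part of Theorem \ref{main}]
By scaling it suffices to consider times in $[0,1]$ and any fixed variance for $W$. Couple walks $X^{(n)}$ with $W$ so that $n^{-1/2}X^{(n)}_{\lfloor nt\rfloor}\to W_t$ uniformly on $[0,1]$, almost surely. Put
$$Z_n:=n^{-b/2}\Delta(X^{(n)}[0,n]),$$
computed with the gauge $\ell_{\sqrt n}$. By (\ref{fixed}) and Fatou's lemma, there is almost surely a subsequence along which $Z_n$ stays below some finite $Z$. Fix such an outcome and subsequence.

For any $s<t$, the trace of $X^{(n)}[\lfloor ns\rfloor,\lfloor nt\rfloor]$ then contains a path $\omega_n$ between its ends such that
$$N(\omega_n,u\sqrt n)\le CZu^{-b}\qquad(n^{-1/2}\le u\le1).$$
The polygonal curve $n^{-1/2}\omega_n$ can thus be cut into at most $CZu^{-b}$ arcs of diameter at most $u$. This holds for every $u\in(0,1]$: for $u$ of order $n^{-1/2}$ or smaller, subdivide the edges and use $b>1$.

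By the compactness criterion of Aizenman and Burchard \cite{AB}, curves with a common bound of this form have equicontinuous parametrizations. A further subsequence therefore converges uniformly, to a curve in $W[s,t]$ from $W_s$ to $W_t$. For each $u\in(0,1]$, the limit is covered by $CZu^{-b}$ balls of radius $2u$. Its upper box dimension is at most $b$.
\end{proof}

\section{Open questions}\label{open}

The shortcuts of Lemma \ref{bridge} are exponentially rare in $1/\e$, so the gap $\beta-b$ obtained here is presumably far smaller than the true one. Can one prove an explicit upper bound below $5/4$ in the plane? Shortcuts across places where $\g$ nearly touches itself should be much more frequent than straight ones.

The effective resistance between two vertices of the trace is at most their graph distance, so it also satisfies (\ref{diam}). Is its exponent strictly smaller again? Erased loops provide parallel routes at every scale, which suggests that it is.

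Finally, Theorem \ref{main} shows that geodesics in the trace are much shorter than loop-erased walks, but says little about their shape. Do they have a scaling limit in three dimensions, and how large is their intersection with the loop-erasure of the same walk?

\end{document}
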